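\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Kl}{Kl}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{Murmurations of Maass forms in higher rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given $n\ge3$, we prove that the Hecke--Maass cusp forms for $PGL_n(\Z)$ whose spectral parameters are generic and of size $T$ exhibit murmurations at the primes $p\asymp T^n$, and we compute the density. The forms are counted with a smooth spectral cutoff and without harmonic weights, and the result is unconditional. In short spectral windows the limit is an explicit measure supported on the $n$th powers of rational numbers. We deduce this from an asymptotic formula, with a power saving, for the trace of the $p$th Hecke operator twisted by the root number. The formula holds for every prime $p\asymp T^n$ when $n=3$, and outside a thin set of primes when $n\ge4$.
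\end{abstract}

\section{Introduction}
In this paper, we determine the correlation between root numbers and Hecke eigenvalues for the Maass forms of level one on $GL_n$, $n\ge3$, as the spectral parameter grows. We first describe the family. We then review what is known about murmurations and state our results.

Let $\cF_n$ be the set of cuspidal automorphic representations of $PGL_n$ over $\Q$ that are spherical at every place. These correspond to the even Hecke--Maass cusp forms for $SL_n(\Z)$; when $n$ is odd, every form is even. Put
\[
\fa=\{t\in\R^n: t_1+\dots+t_n=0\},\qquad d=\frac{n^2+n-2}{2},\qquad Z=\zeta(2)\cdots\zeta(n),
\]
and give $\fa$ the measure $dt_1\cdots dt_{n-1}$. For $\pi\in\cF_n$, let $\lambda_\pi(p)$ be the coefficient of $p^{-s}$ in $L(s,\pi)$. The gamma factor of $L(s,\pi)$ is $\prod_j\Gamma_\R(s-it_j)$, where $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $t_\pi=(t_1,\dots,t_n)\in\fa\otimes\mathbb C$ is the spectral parameter. When $t_\pi$ is real, the functional equation gives
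\[
L(\tfrac12,\pi)=w(\pi)\overline{L(\tfrac12,\pi)},\qquad
w(\pi)=w(t_\pi)=\prod_{j=1}^n\frac{\Gamma_\R(\frac12+it_j)}{\Gamma_\R(\frac12-it_j)}.
\]
We call $w(\pi)$ the root number. It includes the phase of the gamma factor, the usual $\varepsilon$-factor being $1$ throughout the family. The analytic conductor is asymptotic to $\prod_j(|t_j|/2\pi)$ when all the $t_j$ are large.

We say that $y\in\R^n$ is \emph{generic} if $|y_1|,\dots,|y_n|$ are nonzero and distinct. Fix a compact set $\Omega\subset\fa$ of generic points, stable under permutations, and let $h$ be a smooth symmetric function on $\fa$ supported in $\Omega$. We put $h_T(\pi)=h(t_\pi/2\pi T)$ if $t_\pi$ is real, and $h_T(\pi)=0$ otherwise. Define $\omega_h\in C_c^\infty(\R^\times)$ by requiring that
\begin{equation}\label{omega}
\int_{\R^\times}\psi(u)\,\omega_h(u)\frac{du}{|u|}=\frac{nZ}{2^{n-1}n!}\int_\fa\psi(y_1\cdots y_n)\,h(y)\prod_{i<j}|y_i-y_j|\,dy
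\end{equation}
for all continuous $\psi$, and let $V_h$ be the value of \eqref{omega} for $\psi=1$. Weyl's law \cite{Mul}, \cite[Theorem 1.1]{MT} states that, for fixed $h$,
\begin{equation}\label{weyl}
\sum_{\pi\in\cF_n}h_T(\pi)=(V_h+o(1))\,T^d.
\end{equation}
Thus $\omega_h$ describes the distribution of the conductor, taken with a sign and divided by $T^n$.

\subsection{Known results on murmurations}
He, Lee, Oliver and Pozdnyakov \cite{HLOP} found numerically that the Frobenius traces of elliptic curves correlate with the root number when the prime is comparable to the conductor. Zubrilina \cite{Zub} proved such a law for holomorphic newforms of squarefree level, and Sarnak \cite{Sar} formulated the problem for general families of $L$-functions. On $GL_2$, the weight aspect was treated in \cite{BBLL} and the depth aspect in \cite{BKLMY}. Symmetric square lifts are considered in \cite{LD}.

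For Maass forms on $SL_2(\Z)$, the problem was solved by Booker, Lee, Lowry-Duda, Seymour-Howell and Zubrilina \cite{BLLSZ}, assuming the Riemann hypothesis for the $L$-functions of Dirichlet characters and of Maass forms. Their limit, which also occurs in \cite{BBLL}, is the measure
\begin{equation}\label{nu2}
\nu_2(E)=\frac1{\zeta(2)}\sum_{(q/a)^2\in E}\frac{\mu(q)^2}{\varphi(q)^2\sigma_1(q)}\Big(\frac qa\Big)^3.
\end{equation}
Here and below, $a$ and $q$ run over pairs of coprime positive integers.

The first result in higher rank is the recent theorem of Tomczak \cite{Tom}. He takes $n$ to be an odd prime, fixes the archimedean test function, and considers representations that are supercuspidal of growing depth at a fixed nonempty set of primes. He obtains a limit with error $o(1)$, without averaging over $p$. His proof uses the Riemann hypothesis for Dirichlet $L$-functions and Dedekind zeta functions, for which he cites recently announced proofs. We do not use these. As far as we know, the spectral aspect has been open for every $n\ge3$. The bound of Matz and Templier \cite{MT} for the trace of the $p$th Hecke operator on $\cF_n$ is nontrivial only when $p$ is less than a small power of $T$, whereas murmurations occur at $p\asymp T^n$.

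\subsection{Main results}
\subsubsection{The murmuration density}
Throughout, $\ell$ and $p$ denote primes. Put
\[
c(q)=\mu(q)^n\prod_{\ell\mid q}\prod_{j=1}^n\frac1{\ell^j-1}.
\]

\begin{theorem}\label{density}
Let $n\ge3$. Fix a nonzero $h\ge0$ as above, $y>0$, and $\beta>7/12$. Let $P=yT^n$, and suppose that $P^\beta\le Y=o(P)$. Then
\[
\lim_{T\to\infty}\frac{\sum_{P<p\le P+Y}\sum_{\pi\in\cF_n}h_T(\pi)\overline{w(\pi)}\lambda_\pi(p)\sqrt p}{\sum_{P<p\le P+Y}\sum_{\pi\in\cF_n}h_T(\pi)}=M_h(y),
\]
where
\[
M_h(y)=\frac1{ZV_h}\sum_{a,q}c(q)\Big(\frac qa\Big)^{n^2/2}\sum_\pm\omega_h\Big(\pm\frac{a^ny}{q^n}\Big).
\]
The function $M_h$ is continuous and is not identically zero.
\end{theorem}

\subsubsection{Short spectral windows}
Next we let the support of $h$ shrink with $T$. In what follows, $\delta>0$ is a small constant and $\|h\|$ is the $C^{k_0}$-norm of $h$, where $\delta$ and $k_0$ depend only on $n$.

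\begin{theorem}\label{window}
Let $n\ge3$, and let $y^0\in\Omega$ satisfy $|y_1^0\cdots y_n^0|=1$. Suppose that $h\ge0$ varies with $T$ so that $V_h=1$, $\|h\|\le T^{\delta/2}$, and the support of $h$ shrinks to the set of permutations of $y^0$. Let $E\subset(0,\infty)$ be a compact interval whose endpoints are not $n$th powers of rational numbers. Then
\[
\lim_{T\to\infty}\frac1{T^{d+n/2}}\sum_{p/T^n\in E}\log p\sum_{\pi\in\cF_n}h_T(\pi)\overline{w(\pi)}\lambda_\pi(p)
=\frac1Z\sum_{(q/a)^n\in E}c(q)\Big(\frac qa\Big)^{n(n+1)/2}.
\]
\end{theorem}

\begin{remark}
The hypotheses allow smooth spectral windows of radius $T^{1-\delta'}$ for some $\delta'>0$. Setting $n=2$ on the right-hand side gives \eqref{nu2}. We do not treat sharp spectral cutoffs or nongeneric parameters.
\end{remark}

\subsubsection{The trace at a single prime}
Both theorems follow from an asymptotic formula in which $p$ is not averaged. Write $e(x)=e^{2\pi ix}$. For $\gcd(m,q)=1$, let
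\[
\Kl_n(m;q)=\sum_{\substack{x_1,\dots,x_n\bmod q\\ x_1\cdots x_n\equiv m}}e\Big(\frac{x_1+\dots+x_n}q\Big),\qquad
c\Big(\frac aq;m\Big)=\frac{q^{n(n-1)/2}\Kl_n(a^nm;q)}{|SL_n(\Z/q\Z)|}.
\]
The second quantity depends only on $a/q$ modulo $1$. Since $|SL_n(\Z/q\Z)|\ge q^{n^2-1}/Z$, the trivial bound gives
\begin{equation}\label{cbound}
|c(a/q;m)|\le Zq^{-n(n-1)/2}\le Zq^{-3}.
\end{equation}
We also put $C_\Omega=2\pi\max_{y\in\Omega}\|y\|$ and
\[
\Theta(p)=T^{n-d}\sum_{\pi'\in\cF_{n-1},\ \|t_{\pi'}\|\le C_\Omega T}|\lambda_{\pi'}(p)|,\qquad
\mathcal E(p)=T^{d-\delta}+T^{d+1-n/2+\epsilon}\,\Theta(p).
\]
The Ramanujan conjecture for $GL_{n-1}$ would give $\Theta(p)\ll1$.

\begin{theorem}\label{trace}
Let $n\ge3$, and let $p\asymp T^n$ be prime. Then
\begin{equation}\label{main}
\sqrt p\sum_{\pi\in\cF_n}h_T(\pi)\overline{w(\pi)}\lambda_\pi(p)
=\frac{T^d}Z\sum_{m=\pm p}\ \sum_{\substack{a,q\\ p\nmid q}}c\Big(\frac aq;m\Big)\Big(\frac qa\Big)^{n^2/2}\omega_h\Big(\frac{a^nm}{q^nT^n}\Big)+O\big(\|h\|\mathcal E(p)\big).
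\end{equation}
If the factor $\overline{w(\pi)}$ is omitted, the left-hand side is $O(\|h\|\mathcal E(p))$. Moreover, $\mathcal E(p)\ll T^{d-\delta}$ for every $p\asymp T^n$ if $n=3$, and for all but $O(T^{2+3\delta})$ of these primes if $n\ge4$.
\end{theorem}

\begin{remark}
Weighting a family that is not self-dual by the conjugate of the root number was suggested in \cite{SS}, and is the convention of \cite{Tom}. The second assertion shows that, in the spectral aspect, the phase of the gamma factor has to be counted as part of the root number.
\end{remark}

We now outline the proof. In Section~\ref{sec2} we construct a test function whose transform is $h_T\overline w$ up to a negligible error. Because $p$ is prime, only elliptic classes occur on the geometric side of the trace formula. The term $\Theta(p)$ comes from the Eisenstein series of $GL_{n-1}\times GL_1$. The geometric side is a sum of class numbers over integral polynomials with constant term $\pm p$, concentrated where the roots satisfy $\pm\theta_1\pm\dots\pm\theta_n=O(1)$. In Section~\ref{sec3} we replace almost all of the class numbers by short singular series, using a theorem of Lemke Oliver, Thorner and Zaman \cite{LOTZ}. In Section~\ref{sec4} we apply Poisson summation. If the signs are all equal, the signed sum of the roots is an integer, and this produces the main term. For the other choices of signs the phase has no stationary point.

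Poisson summation over characteristic polynomials goes back to \cite{FLN,Alt}. The idea of averaging over the middle coefficients to obtain a result for a single prime is in \cite{Tom}, as are the local densities of the trace and determinant and their relation to hyper-Kloosterman sums.

\section{The trace formula}\label{sec2}
By linearity we assume that $\|h\|\le1$ until Theorem~\ref{trace} is proved, and we take $T$ large. Implied constants may depend on $n$, $\Omega$, $\epsilon$ and the constants in $p\asymp T^n$. We fix a large $A=A(n)$ and call a quantity \emph{negligible} if it is $O(T^{-A})$. Only boundedly many derivatives of $h$ will be used, and this determines $k_0$. We decrease $\delta$ finitely many times.

\subsection{Preliminaries}
\subsubsection{The spherical transform}
Let $G=PGL_n(\R)$, $\Gamma=PGL_n(\Z)$ and $K=PO(n)$. Let $U$ be the upper triangular unipotent group with Lebesgue measure, and let $\rho$ be half the sum of the positive roots. We use the Haar measure $dx=dH\,du\,dk$ for $x=e^Huk$, where $H\in\fa$ and $K$ has volume $1$. For $f\in C_c^\infty(K\backslash G/K)$, put
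\[
g(H)=e^{\rho(H)}\int_Uf(e^Hu)\,du,\qquad \hat f(t)=\int_\fa g(H)e^{-it\cdot H}\,dH.
\]
Then $f$ acts by $\hat f(t)$ on the spherical vector with parameter $t$. Every symmetric $g\in C_c^\infty(\fa)$ arises from some $f$, whose support is bounded in terms of that of $g$ \cite[Chapter IV, \S7]{Hel}. The parameter $t$ of a unitary spherical representation has bounded imaginary part, and $\bar t$ is a permutation of $t$. Hence $\re t$ is nongeneric whenever $t$ is not real.

In this normalization, $\Gamma\backslash G$ has volume $2^{1-n}\prod_{j=2}^n\Gamma_\R(j)\zeta(j)$. The Plancherel measure at $t=2\pi y$ is asymptotic, away from the walls, to $\frac n{n!}\prod_{j=2}^n\Gamma_\R(j)^{-1}\prod_{i<j}|y_i-y_j|\,dy$. This accounts for the constant in \eqref{omega} and \eqref{weyl}.

\subsubsection{Cusp forms}
Let $\cF_1$ consist of the trivial character. For $X\ge1$ and $\pi\in\cF_k$, we have
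\begin{gather}
\#\{\pi'\in\cF_k:\|t_{\pi'}\|\le X\}\ll X^{(k^2+k-2)/2},\label{count}\\
|\lambda_\pi(p)|\le kp^{\frac12-\frac1{k^2+1}},\qquad
\sum_{p\le X}|\lambda_\pi(p)|^2\ll X^{1+\epsilon}(1+\|t_\pi\|)^\epsilon.\label{hecke}
\end{gather}
The first two bounds are in \cite{Mul} and \cite{LRS}. The third follows from the estimate $L(1+\epsilon,\pi\times\tilde\pi)\ll(1+\|t_\pi\|)^\epsilon$ of \cite{Li}. For $k=n-1$ the exponent in \eqref{count} is $d-n$, so the Cauchy--Schwarz inequality gives
\begin{equation}\label{theta}
\sum_{p\ll T^n}\Theta(p)^2\ll T^{n+\epsilon}.
\end{equation}
When $n=3$, the Kim--Sarnak bound $|\lambda_{\pi'}(p)|\le2p^{7/64}$ \cite{KS} gives $\Theta(p)\ll T^{21/64}$. These two estimates imply the last assertion of Theorem~\ref{trace}.

\subsubsection{Eisenstein series}
Let $\sigma$ be an everywhere spherical representation in the discrete spectrum of a Levi subgroup $M$. Let $E(x,\sigma,\nu)$ be the unitary Eisenstein series attached to its unit spherical vector, with parameter $t_\sigma+\nu$. Let $\Lambda^\tau$ be Arthur's truncation operator, where $\tau\in\fa$ is sufficiently dominant. Jana and Kamber \cite[Theorem 3]{JK} proved that
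\begin{equation}\label{JK}
\int_{\|\nu-\nu_0\|\le1}\|\Lambda^\tau E(\cdot,\sigma,\nu)\|_2^2\,d\nu\ll\big((1+\|\tau\|)\log(2+\|t_\sigma\|+\|\nu_0\|)\big)^{n-1}.
\end{equation}
Their bound contains a multiplicity factor, which is $O_n(1)$ here by the classification of the discrete spectrum \cite{MW}. That classification also shows that $\re(t_\sigma+\nu)$ has two equal coordinates if $\sigma$ is not cuspidal.

\subsection{The test function}
Products of vectors are taken coordinatewise, and a dot denotes the scalar product.

\begin{lemma}\label{test}
There is a symmetric $W\in C_c^\infty(\R^n)$, supported in a fixed compact set of generic points, with bounded derivatives and with $W=h+O(1/T)$ on $\fa$, such that the following holds. If $f$ corresponds to
\begin{equation}\label{g}
g(H)=n\sum_{\kappa\in\{\pm1\}^n}\int_0^\infty W\Big(\frac{r\kappa e^H}T\Big)\,e\Big(r\sum_j\kappa_je^{H_j}\Big)\,r^{n/2}\frac{dr}r,
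\end{equation}
then $f$ is supported in a fixed compact set, and
\begin{equation}\label{fhat}
\hat f(t)=O\big((T+\|t\|)^{-A}\big)+
\begin{cases}h(t/2\pi T)\overline{w(t)}&\text{if }t\in\fa,\\
0&\text{if $\im t\ll1$ and $\re t$ is nongeneric.}\end{cases}
\end{equation}
\end{lemma}

\begin{proof}
Extend $h$ to a smooth symmetric function on $\R^n$ supported in a fixed compact set $\Omega'$ of generic points. For any symmetric $W$ supported in $\Omega'$, the function $g$ is supported in a fixed compact set of vectors with distinct coordinates. Write $t=2\pi Ty$. The substitution $Tx=r\kappa e^H$ gives
\[
\hat f(t)=T^{n/2}\int_{\R^n}W(x)\,|x_1\cdots x_n|^{-1/2}\,e\Big(T\sum_j(x_j-y_j\log|x_j|)\Big)\,dx.
\]
If $\im t\ll1$ and $\re y$ lies outside a small fixed neighborhood of $\Omega'$, integration by parts gives $\hat f(t)\ll(T+\|t\|)^{-A}$.

For real $y$ in that neighborhood, the only critical point is $x=y$, and the Hessian there is $\mathrm{diag}(1/y_j)$. The leading term of the stationary phase expansion \cite[Theorem 7.7.5]{Hor} is
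\[
W(y)\,e\Big(T\sum_j(y_j-y_j\log|y_j|)+\frac18\sum_j\mathrm{sgn}\,y_j\Big).
\]
Since $\sum y_j=0$, the exponential is also the leading term of Stirling's expansion of $\overline{w(t)}$. Dividing one expansion by the other, we obtain
\[
\hat f(t)=\overline{w(t)}\sum_{0\le k<A}T^{-k}D_kW(y)+O(T^{-A}).
\]
Here $D_0$ is the identity, and the $D_k$ are differential operators on $(\R^\times)^n$ that are independent of $T$ and commute with permutations. We take $W=\sum_{k<A}T^{-k}W_k$, where $W_0=h$ and $W_k=-\sum_{j=1}^kD_jW_{k-j}$.
\end{proof}

The kernel of the $p$th Hecke operator composed with $f$ is, on the diagonal,
\[
\cK(x)=\frac12p^{-(n-1)/2}\sum_{\gamma\in M_n(\Z),\ \det\gamma=\pm p}f(x^{-1}\gamma x).
\]
If $\gamma$ contributes, then all its eigenvalues have absolute value $\asymp p^{1/n}\asymp T$. Its characteristic polynomial is therefore \emph{irreducible}, since in any factorization one factor would have constant term $\pm1$.

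\subsection{The spectral side}
\begin{lemma}\label{spec}
We have
\[
\sqrt p\int_{\Gamma\backslash G}\cK(x)\,dx=\sqrt p\sum_{\pi\in\cF_n}h_T(\pi)\overline{w(\pi)}\lambda_\pi(p)+O(\mathcal E(p)).
\]
\end{lemma}

\begin{proof}
Consider the Siegel set of all $x=ue^Hk$ with $|u_{ij}|\le1/2$ for $i<j$ and $H_j-H_{j+1}\ge\log(\sqrt3/2)$. Let $\mathcal X$ be the image in $\Gamma\backslash G$ of the part where $H_j-H_{j+1}\le A\log T$ for all $j$. If $f(x^{-1}\gamma x)\ne0$, then $e^{-H}\gamma e^H=O(T)$. If also $H_j-H_{j+1}>A\log T$ for some $j$, this forces $\gamma$ to be block upper triangular, which is impossible. Thus $\cK$ vanishes outside $\mathcal X$, and we integrate over $\mathcal X$ the spectral expansion \cite[\S7]{Art}
\[
\cK(x)=\sum_{\pi\in\cF_n}\hat f(t_\pi)\lambda_\pi(p)|\phi_\pi(x)|^2+\sum_{M,\sigma}c_M\int\hat f(t_\sigma+\nu)\lambda_{\sigma,\nu}(p)|E(x,\sigma,\nu)|^2\,d\nu.
\]
Here $\|\phi_\pi\|_2=1$, the $c_M$ are constants, and the second sum includes the residual spectrum. All the Hecke eigenvalues are $O(p^{(n-1)/2})$.

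A cusp form has mean zero on the orbits of the unipotent radical of the $j$th maximal parabolic subgroup. Where $H_j-H_{j+1}>A\log T$, these orbits are tori of diameter $O(T^{-A})$. The Poincar\'e inequality on these tori shows that the mass of $\phi_\pi$ outside $\mathcal X$ is
\[
\ll T^{-2A}\|\nabla\phi_\pi\|_2^2\ll T^{-2A}(1+\|t_\pi\|)^2.
\]
By \eqref{fhat} and \eqref{count}, the cusp forms therefore give the stated sum, with error $O(1)$.

For $x=ue^Hk$ in the Siegel set, reduction theory shows that the value of a fundamental weight on the Iwasawa projection of any rational translate of $x$ exceeds its value on $H$ by at most $O(1)$. Hence $\Lambda^\tau E=E$ on $\mathcal X$ if $\tau$ is a large constant multiple of $(\log T)\rho$, and we may apply \eqref{JK}. The error term in \eqref{fhat} contributes $O(1)$ in total.

It remains to consider $M=GL_{n_1}\times\dots\times GL_{n_r}$ with $r\ge2$, and $\sigma=\pi_1\otimes\dots\otimes\pi_r$ with $\pi_i\in\cF_{n_i}$, where $t_\sigma+\nu$ is real and has norm at most $C_\Omega T$. We have $|\lambda_{\sigma,\nu}(p)|\le\sum_i|\lambda_{\pi_i}(p)|$. By \eqref{count}, the number of such $\sigma$, multiplied by the number of unit balls needed to cover the range of $\nu$, is
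\[
\ll T^{r-1}\prod_iT^{(n_i^2+n_i-2)/2}=T^{d-\sum_{i<j}n_in_j}.
\]
Unless $M$ has type $(n-1,1)$, we have $\sum_{i<j}n_in_j\ge n$. By \eqref{hecke}, the contribution of $M$ to the left-hand side is then $O(T^{d-n+\epsilon}p^{1-1/(n^2+1)})=O(T^{d-\delta})$. The type $(n-1,1)$ contributes $O(\sqrt p\,T^{d-n+1+\epsilon}(1+\Theta(p)))=O(\mathcal E(p))$.
\end{proof}

\subsection{The geometric side}
Let $\chi\in\Z[X]$ be monic and irreducible of degree $n$. Put $R=\Z[X]/(\chi)$ and $F=R\otimes\Q$. Following Yun \cite{Yun}, we attach a zeta function to $R$:
\[
\zeta_R(s)=\sum_{I\supset R}[I:R]^{-s},\qquad L(\chi)=\lim_{s\to1^+}(s-1)\zeta_R(s).
\]
The sum is over the fractional $R$-ideals containing $R$. It has an Euler product, whose factor $\zeta_{R,\ell}$ agrees with that of $\zeta_F$ for $\ell\nmid\disc\chi$.

Suppose that $\chi(0)=\pm p$ and that $\chi$ has $r$ pairs of nonreal roots. Order the roots $\theta_1,\dots,\theta_n$ so that, for $j\le r$, the roots $\theta_{2j-1},\theta_{2j}$ are conjugate, with arguments $\pm\varphi_j$ and $0<\varphi_j<\pi$. Let $H_\chi=(\log|\theta_j|-\frac1n\log p)_j\in\fa$. Let $\alpha_j$ be the difference of the standard basis vectors with indices $2j-1$ and $2j$.

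\begin{lemma}\label{geom}
There are constants $C_r$, with $C_0=2^{-n}$, such that
\begin{equation}\label{geo}
\int_{\Gamma\backslash G}\cK(x)\,dx=\sum_\chi C_rL(\chi)\int_{\R^r}g\Big(H_\chi+\sum_{j\le r}u_j\alpha_j\Big)\prod_{j\le r}\frac{\sin\varphi_j\cosh u_j}{\sinh^2u_j+\sin^2\varphi_j}\,du.
\end{equation}
The sum is over the $\chi$ as above whose roots all have absolute value $\asymp T$.
\end{lemma}

\begin{proof}
The conjugacy classes of integral matrices $\gamma$ with characteristic polynomial $\chi$ correspond to the classes of fractional $R$-ideals $I$. The stabilizers of $\gamma$ in $\Gamma$ and $G$ are $\Gamma_\gamma=\mathrm{End}_R(I)^\times/\{\pm1\}$ and $G_\gamma=(F\otimes\R)^\times/\R^\times$. Unfolding shows that $\chi$ contributes
\[
\frac12p^{-(n-1)/2}\,v(\chi)\int_{G_\gamma\backslash G}f(x^{-1}\gamma x)\,dx,\qquad v(\chi)=\sum_{[I]}\mathrm{vol}(\Gamma_\gamma\backslash G_\gamma).
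\]

Suppose first that $r=0$. Then $G_\gamma$ is conjugate to the product of $\exp\fa$ and a finite group, to which we give volume $1$. With this measure, $\mathrm{vol}(\Gamma_\gamma\backslash G_\gamma)$ is the regulator $\mathcal R_I$ of $\mathrm{End}_R(I)$. The ideals containing $R$ in the class of $I$ are the $z^{-1}I$, with $0\ne z\in I$ taken modulo units, and
\[
[z^{-1}I:R]=|Nz|\sqrt{|\disc\chi|}\big/\mathrm{covol}(I).
\]
By Dirichlet's lattice point count, the number of them with index at most $X$ is asymptotic to $2^{n-1}\mathcal R_IX/\sqrt{|\disc\chi|}$. Hence $v(\chi)=2^{1-n}\sqrt{|\disc\chi|}\,L(\chi)$. After diagonalizing $\gamma$, the orbital integral becomes
\[
\int_Uf(u^{-1}\gamma u)\,du=\prod_{i<j}|1-\theta_j/\theta_i|^{-1}e^{-\rho(H_\chi)}g(H_\chi)=\frac{p^{(n-1)/2}}{\sqrt{|\disc\chi|}}\,g(H_\chi).
\]
This gives the terms with $r=0$.

For $r>0$, the same count gives the same formula for $v(\chi)$ with another constant. Harish-Chandra's descent to $GL_2^r\times GL_1^{n-2r}$, followed by Selberg's formula for an elliptic orbital integral \cite[\S10.6]{Iwa} in each block, replaces $g(H_\chi)$ by a constant multiple of the integral in \eqref{geo}.
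\end{proof}

\section{The singular series}\label{sec3}
For $\ba=(a_1,\dots,a_n)$, let $\chi_\ba=X^n-a_1X^{n-1}+\dots+(-1)^na_n$. Put
\[
\sigma_q(\ba)=q^{n-n^2}\#\{x\in M_n(\Z/q\Z):\det(X-x)\equiv\chi_\ba\},\qquad A_q=\sum_{r\mid q}\mu(q/r)\sigma_r.
\]
These functions are multiplicative in $q$, and they are periodic in $\ba$ modulo $q$. We also put $z_q=q^{1-n^2}|SL_n(\Z/q\Z)|=\prod_{\ell\mid q}\prod_{j=2}^n(1-\ell^{-j})$.

\subsection{Local densities}
The relation between matrix densities and class numbers is well known; see \cite{Gek} for $n=2$, and compare \cite{FLN,Tom}. We need it together with a uniform rate of convergence.

\begin{lemma}\label{local}
There is $c_0=c_0(n)>0$ such that $A_{\ell^k}(\ba)\ll\ell^{-\max(1,c_0k)}$, uniformly in $\ell$, $k\ge1$ and $\ba$. If $\chi_\ba\in\Z[X]$ is irreducible, then
\begin{equation}\label{locid}
\sum_{k\ge0}A_{\ell^k}(\ba)=(1-\ell^{-1})\,z_\ell\,\zeta_{R,\ell}(1).
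\end{equation}
If moreover $\ell\nmid\disc\chi_\ba$, then $A_{\ell^k}(\ba)=0$ for $k\ge2$.
\end{lemma}

\begin{proof}
Let $x\in M_n(\Z_\ell)$ be Haar random. For $j=1,\dots,n-1$ in turn, conjugate $x$ by an element of $1_j\times GL_{n-j}(\Z_\ell)$, depending only on the part of the $j$th column below the diagonal, so that this part becomes $(\ell^{e_j},0,\dots,0)$. In the resulting matrix, which we still call $x$, the entries on and above the diagonal are independent and uniform. They are independent of $\mathbf e=(e_1,\dots,e_{n-1})$, and a given $\mathbf e$ has probability $\prod_j(1-\ell^{j-n})\ell^{-(n-j)e_j}$.

Let $\chi^{(j)}$ be the characteristic polynomial of the lower right block of size $n-j$, with $\chi^{(n)}=1$. Expansion along the first row gives
\[
\det(X-x)=X\chi^{(1)}-\sum_{j=1}^nx_{1j}\,\ell^{e_1+\dots+e_{j-1}}\chi^{(j)}.
\]
Given the last $n-1$ rows, $\det(X-x)$ is thus uniformly distributed on a coset of a lattice of index $\prod_j\ell^{(n-j)e_j}$. So the characteristic polynomial has density
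\begin{equation}\label{series}
\sigma^{(\ell)}(\ba)=\prod_{j=1}^{n-1}(1-\ell^{-j})\sum_{\mathbf e}P_{\mathbf e}(\ba),
\end{equation}
where $P_{\mathbf e}(\ba)$ is the probability, given $\mathbf e$, that this coset contains $\chi_\ba$. The function $P_{\mathbf e}$ is periodic modulo $\ell^{|\mathbf e|}$, where $|\mathbf e|=\sum_je_j$.

If the coset contains $\chi_\ba$, then $\chi^{(j)}$ divides $\chi_\ba$ modulo $\ell^{e_j}$, because $x$ is block triangular modulo $\ell^{e_j}$. Let $Q\in\Z_\ell[X]$ be the monic polynomial whose roots are the sums of $n-j$ of the roots of $\chi_\ba$. Its degree is at most $N=2^n$, and its coefficients are integral polynomials in $\ba$. The trace of the lower right block of size $n-j$ is then a root of $Q$ modulo $\ell^{e_j}$, so it lies within $\ell^{-e_j/N}$ of a root of $Q$. As this trace is uniform in $\Z_\ell$, we obtain
\[
P_{\mathbf e}(\ba)\le N\ell^{-\lceil\max_je_j/N\rceil}.
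\]
In particular $\sigma^{(\ell)}$ is continuous. The function $\sigma_{\ell^k}$ is the average of $\sigma^{(\ell)}$ over residue classes modulo $\ell^k$. The terms of \eqref{series} with $|\mathbf e|<k$ therefore cancel in $A_{\ell^k}=\sigma_{\ell^k}-\sigma_{\ell^{k-1}}$, and
\[
A_{\ell^k}\ll\sum_{r\ge\lceil k/(nN)\rceil}r^n\ell^{-r}\ll\ell^{-\max(1,\,k/(2nN))}.
\]

To prove \eqref{locid}, let $C_\ba$ be the companion matrix of $\chi_\ba$, and let $v_0$ be the first basis vector. The map $(B,\ba)\mapsto(x,v)=(BC_\ba B^{-1},Bv_0)$ is an isomorphism over $\Z$ from $GL_n\times\mathbb A^n$ onto the space of matrices with a cyclic vector. Its inverse is given by $B=(v,xv,\dots,x^{n-1}v)$. Its Jacobian is a unit, and hence equals $\pm(\det B)^{1-n}$ by homogeneity in $B$.

Identify $\Z_\ell^n$ with $R_\ell=\Z_\ell[X]/(\chi_\ba)$. Then $(x,v)$ is integral if and only if $I=B^{-1}\Z_\ell^n$ is an $R_\ell$-module containing $1$. The matrices $B$ giving such an $I$ form a coset of $GL_n(\Z_\ell)$, and the integral of $|\det B|_\ell^{1-n}$ over this coset is $(1-\ell^{-1})z_\ell[I:R_\ell]^{-1}$. This proves \eqref{locid} for almost all $\ba\in\Z_\ell^n$. By Hensel's lemma, the isomorphism class of $R_\ell$ is locally constant where $\disc\chi_\ba\ne0$, so \eqref{locid} holds at all such $\ba$ by continuity. Where $\ell\nmid\disc\chi_\ba$, this class depends only on $\ba$ modulo $\ell$, which gives the last assertion.
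\end{proof}

\subsection{Truncating the series}
An $S_n$-field is a number field of degree $n$ whose normal closure has Galois group $S_n$. We use the following form of the main result of \cite[\S3]{LOTZ}. For every $\eta>0$ there is $\delta_0>0$ such that, for all but $O(Q^\eta)$ of the $S_n$-fields $F$ with absolute discriminant at most $Q$, the quotient $\zeta_F(s)/\zeta(s)$ is holomorphic and nonzero in the rectangle
\begin{equation}\label{region}
\re s\ge1-2\delta_0,\qquad|\im s|\le(\log Q)^3.
\end{equation}
The region in \cite{LOTZ} is given in terms of the discriminant of the normal closure. It contains \eqref{region} once the discriminant exceeds a small power of $Q$, and the remaining fields are absorbed into the exceptional set by Schmidt's polynomial bound for the number of fields \cite{Sch}.

We take $Q=T^{n^2}$ and $\eta=1/n^2$, and we assume that $\delta_0\le\min(c_0/2,1/10)$. We call an irreducible $\chi$ \emph{good} if $F$ is an $S_n$-field other than these $O(T)$ exceptions, and \emph{bad} otherwise. Put
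\[
L_T(\ba)=Z\sum_{q\le T^{1/4}}A_q(\ba)\exp(-qT^{-1/5}).
\]

\begin{lemma}\label{trunc}
Suppose that $\chi_\ba$ is irreducible and $|\disc\chi_\ba|\le T^{n^2}$. Then $L(\chi_\ba)$ and $L_T(\ba)$ are $O(T^\epsilon)$. If $\chi_\ba$ is good, then $L(\chi_\ba)=L_T(\ba)+O(T^{-\delta})$.
\end{lemma}

\begin{proof}
By Lemma~\ref{local}, $\sum_q|A_q|q^{-\epsilon}\ll1$, and this bounds $L_T$. For $\re s>0$, write
\[
\mathcal D(s)=\sum_qA_q(\ba)q^{-s}=\frac{\zeta_F(1+s)}{\zeta(1+s)}\,\mathcal P(s).
\]
If $\ell\nmid\disc\chi_\ba$, then \eqref{locid} gives $A_\ell=(r_\ell-1)/\ell+O(\ell^{-2})$, where $r_\ell$ is the number of roots of $\chi_\ba$ modulo $\ell$. For $\re s\ge-\delta_0$, the Euler factor of $\mathcal P$ is therefore $1+O(\ell^{-2+2\delta_0})$ at such primes, and it is $O(1)$ at the others. So $\mathcal P$ is holomorphic and $O(T^\epsilon)$ in this half-plane. By \eqref{locid},
\[
L(\chi_\ba)=Z\,\mathcal P(0)\,\mathrm{Res}_{s=1}\zeta_F(s).
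\]
Landau's bound $\mathrm{Res}_{s=1}\zeta_F(s)\ll(\log T)^{n-1}$ now gives $L(\chi_\ba)\ll T^\epsilon$.

Suppose that $\chi_\ba$ is good, and let $|t|\le(\log T)^2$. We follow Littlewood's argument. There is a circle with center $2+it$ and radius between $1+\frac32\delta_0$ and $1+2\delta_0$ whose distance from the zeros and the pole of $\zeta$ is $\gg1/\log(|t|+3)$. On this circle $|\zeta|^{-1}\le\exp(O(\log^2(|t|+3)))\ll T$ by \cite[\S9.6]{Tit}, and $|\zeta_F|\le T^{O(1)}$ by convexity. The Borel--Carath\'eodory inequality gives $\log(\zeta_F/\zeta)\ll\log T$ on the concentric circle of radius $1+\frac54\delta_0$. On the circle of radius $\frac12$ this logarithm is $O(1)$. By the three circles theorem, it is $o(\log T)$ on the disc of radius $1+\delta_0$.

Hence $\mathcal D(s)\ll T^\epsilon$ for $\re s\ge-\delta_0$ and $|\im s|\le(\log T)^2$. In the formula
\[
\sum_qA_q(\ba)\exp(-qT^{-1/5})=\frac1{2\pi i}\int_{(1)}\mathcal D(s)\Gamma(s)T^{s/5}\,ds,
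\]
we move the segment $|\im s|\le(\log T)^2$ to $\re s=-\delta_0$. This gives $\mathcal D(0)+O(T^{\epsilon-\delta_0/5})$, and $Z\mathcal D(0)=L(\chi_\ba)$. The terms with $q>T^{1/4}$ are negligible.
\end{proof}

\subsection{Averaging over the coefficients}
From now on we fix $a_n=m\in\{p,-p\}$. For $\xi\in\Q/\Z$, let $\hat A_q(\xi)$ be the mean value of the periodic function $A_q(\ba)e(\xi a_1)$ over $(a_1,\dots,a_{n-1})\in\Z^{n-1}$. Define $\hat\sigma_q(\xi)$ in the same way. Both vanish unless $q\xi=0$ in $\Q/\Z$.

\begin{lemma}\label{mean}
If $p\nmid q$, then $\sum_{\xi\in\Q/\Z}|\hat A_q(\xi)|\ll q^{-2+\epsilon}$. If the denominator of $\xi$ is prime to $p$, then
\[
Z\sum_{p\nmid q}\hat A_q(\xi)=z_p^{-1}c(\xi;m).
\]
\end{lemma}

\begin{proof}
Let $\gcd(am,q)=1$, and consider the sum of $e(a\tr x/q)$ over all $x$ modulo $q$ with $\det x\equiv m$. Replace $x$ by $ux$, and average over the upper triangular unipotent $u$ modulo $q$. Since $\tr(ux)=\tr x+\sum_{i<j}u_{ij}x_{ji}$, only upper triangular $x$ survive. The sum therefore equals $q^{n(n-1)/2}\Kl_n(a^nm;q)$; over finite fields this evaluation is in \cite{Kim}. Thus $c(a/q;m)$ is the mean of $e(a\tr x/q)$ over the matrices of determinant $m$ modulo $q$. The mean is unchanged if the modulus is replaced by a multiple prime to $p$. It follows that
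\[
\hat\sigma_q(\xi)=z_q\,c(\xi;m)\qquad\text{whenever $p\nmid q$ and $q\xi=0$.}
\]

Let $\ell\ne p$ and $k\ge1$. Then $\hat A_{\ell^k}(\xi)=z_\ell c(\xi;m)$ if $\xi$ has denominator $\ell^k$, and $\hat A_\ell(0)=z_\ell-1$. All other values of $\hat A_{\ell^k}$ vanish. By \eqref{cbound}, $\sum_\xi|\hat A_{\ell^k}(\xi)|\ll\ell^{-2k}$, and the first claim follows by multiplicativity. For the second, use $\sum_{r\mid q}\hat A_r=\hat\sigma_q$, and let $q$ run through the prime-to-$p$ parts of the factorials.
\end{proof}

\section{The arithmetic sum}\label{sec4}
In this section, we evaluate \eqref{geo} for the function $g$ in \eqref{g}.

\subsection{Analytic setup}
Consider first a term of \eqref{geo} with a pair of nonreal roots. On the support of $g$ we have $|u_j|\asymp1$, so the product in \eqref{geo} has bounded derivatives, uniformly in the $\varphi_j$. The derivative in $u_1$ of the phase in \eqref{g} is $r(\kappa_1e^{H_1}-\kappa_2e^{H_2})$, where $r\asymp T$ is the variable of integration in \eqref{g}. This derivative has size $T$, because $W$ is supported on generic points. There are $T^{O(1)}$ polynomials, so integration by parts shows that these terms are negligible in total.

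We now regard $\ba=(a_1,\dots,a_{n-1})$ as a real variable, with $a_n=m$. If $\chi_\ba$ has real roots $\theta_1>\dots>\theta_n$, put
\[
\Phi_m(\ba)=\sum_{\kappa\in\{\pm1\}^n}\int_0^\infty W(\xi\kappa\theta/T)\,e(\xi\,\kappa\cdot\theta)\,\xi^{n/2-1}\,d\xi.
\]
Otherwise put $\Phi_m(\ba)=0$. For totally real $\chi=\chi_\ba$, the substitution $r=\xi p^{1/n}$ gives $g(H_\chi)=n\sqrt p\,\Phi_m(\ba)$. Hence
\begin{equation}\label{real}
\sqrt p\int_{\Gamma\backslash G}\cK(x)\,dx=\frac{np}{2^n}\sum_{m=\pm p}\ \sum_{\ba\in\Z^{n-1}}L(\chi_\ba)\Phi_m(\ba)+O(1).
\end{equation}

Write $a_k=T^kb_k$ and $\theta=Ty(\bb)$. On the support of the integrand, $\xi\asymp1$ and $y$ lies in a fixed compact set of generic points. Near this set, $\bb\mapsto y(\bb)$ is a local diffeomorphism onto the hypersurface $y_1\cdots y_n=m/T^n$, with bounded derivatives. In particular $\Phi_m$ is smooth and compactly supported. By Lagrange multipliers, for real $\beta_1,\dots,\beta_n$ we have
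\begin{equation}\label{crit}
\nabla_\bb\sum_j\beta_jy_j(\bb)=0\quad\Longrightarrow\quad\beta_1y_1=\dots=\beta_ny_n.
\end{equation}
We also note that $d-n=n(n-1)/2-1\ge2$.

\subsection{Removing the bad polynomials}
\begin{lemma}\label{bad}
We have
\[
\sum_{\ba\in\Z^{n-1}}|\Phi_m(\ba)|\ll T^{d-n},\qquad\sum_{\chi_\ba\text{ bad}}|\Phi_m(\ba)|\ll T^{d-n-1/2+\epsilon}.
\]
\end{lemma}

\begin{proof}
Integration by parts in $\xi$ gives $\Phi_m\ll\Psi$, where $\Psi=\sum_\kappa(1+T|\kappa\cdot y|)^{-2}$. Partition $\Z^{n-1}$ into boxes in which $a_1$ is fixed and each of $a_2,\dots,a_{n-1}$ runs over $\lfloor T\rfloor$ consecutive integers. In the coordinates $\bb$, the union of the unit cubes centered at the points of a box has diameter $O(1/T)$. So $\Psi$ varies by a bounded factor on this union, if the box meets the support of $\Phi_m$. Since the $|y_j|$ are distinct, \eqref{crit} shows that $\kappa\cdot y(\bb)$ has no critical point. The sum of $\Psi$ over all these boxes is therefore
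\[
\ll T^{n(n-1)/2}\int\Psi\,d\bb\ll T^{n(n-1)/2-1},
\]
where the integral is over a small fixed neighborhood of the support. This proves the first bound.

Next we show that, in each box, the proportion of $\ba$ for which $\chi_\ba$ is irreducible with Galois group other than $S_n$ is $O(T^{-1/2}\log T)$. We use Gallagher's method \cite{Gal}. Let $\ell\le\sqrt T$, and consider the variety over $\mathbb F_\ell$ defined by
\[
x_1+\dots+x_n=a_1,\qquad x_1\cdots x_n=m.
\]
Eliminating $x_n$ gives a quadratic polynomial in $x_1$ whose constant term is a unit and whose reversal is Eisenstein at $x_2$. So the variety is absolutely irreducible, of dimension $n-2\ge1$. If it were contained in one hyperplane $x_i=x_j$, then by symmetry it would be contained in all of them, and it would be finite. Hence it is contained in none.

For an \'etale $\mathbb F_\ell$-algebra of degree $n$, the elements of trace $a_1$ and norm $m$ are the rational points of a twist of this variety. By the Lang--Weil estimate \cite{LW}, $\ell^{n-2}(1+O(\ell^{-1/2}))$ of them have separable characteristic polynomial. Each such polynomial arises at most $n!$ times. Thus, once $\ell$ exceeds a constant depending on $n$, each squarefree factorization type occurs for $\gg\ell^{n-2}$ classes $(a_2,\dots,a_{n-1})$ modulo $\ell$. By the large sieve in $n-2$ variables \cite{Gal}, the proportion of a box on which a given type occurs for no $\ell\le\sqrt T$ is $O(T^{-1/2}\log T)$. A transitive group containing an $(n-1)$-cycle and a transposition is $S_n$, so the claim follows. These polynomials therefore contribute $O(T^{d-n-1/2+\epsilon})$.

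Finally, let $F$ be one of the $O(T)$ exceptional $S_n$-fields. A polynomial in the support of $\Phi_m$ that defines $F$ has a root in $\mathcal O_F$ of norm $\pm p$, all of whose conjugates have size $T$. There are at most $n$ ideals of norm $p$. Two such roots that generate the same ideal have as their ratio a unit with bounded conjugates, and there are $O(1)$ such units. Since $\Phi_m\ll1$, the exceptional fields contribute $O(T)$.
\end{proof}

\subsection{Poisson summation}
For $u\in\R^\times$, let $J(u)$ be the integral over $(b_2,\dots,b_{n-1})\in\R^{n-2}$ of the value of $h$ at the roots of $\chi_{(0,b_2,\dots,b_{n-1},u)}$. This value is taken to be $0$ if the roots are not all real. The Jacobian of the map from roots to coefficients is $\prod_{i<j}|y_i-y_j|$, so \eqref{omega} gives
\begin{equation}\label{J}
\omega_h(u)=2^{1-n}nZ\,|u|\,J(u).
\end{equation}

\begin{lemma}\label{poisson}
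With $\xi$ running over the nonzero rational numbers with denominator prime to $p$, we have
\[
\sum_{\ba\in\Z^{n-1}}L(\chi_\ba)\Phi_m(\ba)=T^{d-n}\Big(\sum_\xi c(\xi;m)\,|\xi|^{3n/2-1-d}J(m\xi^n/T^n)+O(T^{-\delta})\Big).
\]
\end{lemma}

\begin{proof}
By Lemmas~\ref{trunc} and~\ref{bad}, we may replace $L(\chi_\ba)$ by $L_T(\ba)$. For $q\le T^{1/4}$, Poisson summation gives
\[
\sum_\ba A_q(\ba)\Phi_m(\ba)=\sum_{\eta\in q^{-1}\Z^{n-1}}B_q(\eta)\,\hat\Phi_m(\eta).
\]
Here $B_q(\eta)\ll1$ is the mean value of $A_q(\ba)e(\eta\cdot\ba)$, and
\[
\hat\Phi_m(\eta)=T^{n(n-1)/2}\sum_\kappa\int_0^\infty\!\!\int W(\xi\kappa y)\,e\Big(T\xi\,\kappa\cdot y-\sum_{k<n}T^k\eta_kb_k\Big)\,d\bb\ \xi^{n/2-1}d\xi.
\]
If $\max_kT^k|\eta_k|$ exceeds a large constant multiple of $T$, integration by parts saves any fixed power of this maximum. These $\eta$ are negligible in total. Since $T^2/q\ge T^{7/4}$, we are left with $\eta=(\eta_1,0,\dots,0)$ and $\eta_1\ll1$. For these, $B_q(\eta)=\hat A_q(\eta_1)$, and the phase is $T\sum_j\beta_jy_j$ with $\beta_j=\xi\kappa_j-\eta_1$.

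Suppose that this phase has a critical point in $\bb$. As $n\ge3$, there are $i\ne j$ with $\kappa_i=\kappa_j$, and so $\beta_i=\beta_j$. Since $y_i\ne y_j$, \eqref{crit} forces $\beta_i=0$, and then $\beta_1=\dots=\beta_n=0$. Thus $\kappa=\pm(1,\dots,1)$. For every other $\kappa$, the gradient of the phase is $\gg T$ by compactness, and the integral is negligible.

For $\kappa=\pm(1,\dots,1)$ we have $\kappa\cdot y=\pm b_1$. These two terms combine into
\[
T^{n(n-1)/2}\iint_{\R^2}V(\xi,b_1)\,e(Tb_1(\xi-\eta_1))\,d\xi\,db_1,\qquad
V(\xi,b_1)=|\xi|^{n/2-1}\int W(\xi y)\,db_2\cdots db_{n-1}.
\]
The function $V$ is smooth and compactly supported, with bounded derivatives. By Fourier inversion, the expression equals $T^{d-n}(V(\eta_1,0)+O(1/T))$. When $b_1=0$ we have $\xi y\in\fa$, where $W=h+O(1/T)$. Taking $\xi^kb_k$ as new variables, and using $2+\dots+(n-1)=d-n$, we find that
\[
V(\xi,0)=|\xi|^{3n/2-1-d}J(m\xi^n/T^n)+O(1/T).
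\]
The main term here vanishes unless $|\xi|\asymp1$.

It remains to sum over $q$ and $\eta_1$ with the weights $Z\exp(-qT^{-1/5})\hat A_q(\eta_1)$. By the first part of Lemma~\ref{mean}, the sum converges absolutely. We may remove the exponential and extend the sum to all $q$ prime to $p$, at a cost of $O(T^{d-n-1/5+\epsilon})$. The second part of that lemma completes the proof, since $z_p=1+O(p^{-2})$.
\end{proof}

\section{Completion of the proofs}
\subsection{Proof of Theorem~\ref{trace}}
\begin{proof}
We combine Lemma~\ref{spec}, \eqref{real}, Lemma~\ref{poisson} and \eqref{J}. Since $n/2-1-d=-n^2/2$, the left-hand side of \eqref{main} equals
\[
\frac{T^d}{2Z}\sum_{m=\pm p}\sum_\xi c(\xi;m)\,|\xi|^{-n^2/2}\,\omega_h(m\xi^n/T^n)+O(\mathcal E(p)).
\]
The summand is invariant under $(\xi,m)\mapsto(-\xi,(-1)^nm)$. Restricting to $\xi=a/q>0$ gives \eqref{main}.

Now omit the factor $\overline w$. Let $g_0(H)=T^{n-1}\check h(TH)$ be the Schwartz function whose transform is $h(t/2\pi T)$. We take $g=\psi g_0$, where $\psi\in C_c^\infty(\fa)$ is fixed, symmetric, and equal to $1$ near $0$. Then \eqref{fhat} holds with $1$ in place of $\overline w$. For real $t$ this is because $(1-\psi)g_0$ and its derivatives are negligible. For nongeneric $\re t$ it follows by writing $\hat f$ as the convolution of $h(\cdot/2\pi T)$ with the transform of $\psi$. The proofs of Lemmas~\ref{spec} and~\ref{geom} now apply without change.

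Each factor of the product in \eqref{geo} has integral $\pi$, so each term of \eqref{geo} is $O(T^{n-1+\epsilon})$. Put $\eta=1/(10n)$. As $H_\chi$ is orthogonal to the $\alpha_j$, a term is negligible unless $\|H_\chi\|\le T^{\eta-1}$. Since $h$ vanishes near the walls, $\check h$ is, for any $N$, the $N$th derivative along $\alpha_j$ of a Schwartz function. Integrating by parts in $u_j$, we see that a term is also negligible unless $\sin\varphi_j\le T^{\eta-1}$ for all $j$.

In the remaining terms, every root of $\chi$ is $\pm p^{1/n}+O(T^\eta)$. Given the signs, $a_k$ lies in an interval of length $O(T^{k-1+\eta})$ for each $k<n$. There are thus $O(T^{(n-1)(n-2)/2+1/10})$ such polynomials, and
\[
\sqrt p\int_{\Gamma\backslash G}\cK(x)\,dx\ll T^{n^2/2+1/10+\epsilon}\ll T^{d-1/3}.
\]
This proves the second assertion. The last assertion was deduced from \eqref{theta} and the Kim--Sarnak bound in Section~\ref{sec2}.
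\end{proof}

\subsection{Proof of Theorem~\ref{density}}
\begin{proof}
We use the prime number theorem in intervals of length at least $P^\beta$, $\beta>7/12$, for progressions to a fixed modulus \cite{Hux}. In particular, $(P,P+Y]$ contains $\asymp Y/\log P$ primes. By \eqref{theta} and the Cauchy--Schwarz inequality, the mean of $\Theta(p)$ over these primes is
\[
\ll T^\epsilon(P/Y)^{1/2}\ll T^{5n/24+\epsilon}.
\]
For $n\ge4$ we have $1-n/2+5n/24<0$, so the mean of $\mathcal E(p)$ is $o(T^d)$. For $n=3$ this holds for each prime.

Summing $\Kl_n(m;q)$ over the units $m$ modulo $q$ gives $\mu(q)^n$. For fixed $a$ and $q$, the mean of $c(a/q;\pm p)$ therefore tends to
\[
\frac{\mu(q)^nq^{n(n-1)/2}}{|GL_n(\Z/q\Z)|}=c(q).
\]
Only $a\asymp q$ occur in \eqref{main}, so \eqref{cbound} allows us to pass to the limit term by term. Together with \eqref{weyl}, this gives the stated limit. The series for $M_h$ converges locally uniformly, so $M_h$ is continuous.

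To see that $M_h\ne0$, define $s\in\R$ by $ns+n^2/2=2$. Then, with absolute convergence,
\[
\int_0^\infty M_h(y)\,y^s\frac{dy}y=\frac{\zeta(2)}{ZV_h}\prod_\ell\big(1+c(\ell)(\ell^2-1)\big)\int_{\R^\times}\omega_h(u)|u|^s\frac{du}{|u|}.
\]
This is positive, since $|c(\ell)|(\ell^2-1)\le1/(\ell^3-1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{window}}
\begin{proof}
Multiply \eqref{main} by $T^{-d-n/2}p^{-1/2}\log p$, and sum over $p/T^n\in E$. By \eqref{theta} and the assumption $\|h\|\le T^{\delta/2}$, the error terms contribute $o(1)$. The term indexed by $\xi=a/q$ is $Z^{-1}\xi^{-n^2/2}$ times
\begin{equation}\label{last}
\frac1{T^n}\sum_\pm\sum_{p/T^n\in E}(\log p)\,c(\xi;\pm p)\,(p/T^n)^{-1/2}\,\omega_h(\pm p\xi^n/T^n).
\end{equation}
Split the range of $p$ into intervals of length $\asymp T^{2n/3}$. Since $\omega_h$ and $\omega_h'$ are $O(T^{\delta/2})$, the product of the last two factors in \eqref{last} varies by $o(1)$ on each interval. Recall that $\omega_h\ge0$ and $V_h=1$. The prime number theorem in short intervals and \eqref{cbound} show that \eqref{last} is $O(q^{-3})$, uniformly for $\xi\asymp1$. For fixed $\xi$, the same theorem in progressions modulo $q$ shows that \eqref{last} equals
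\[
c(q)\sum_\pm\int_Ey^{-1/2}\,\omega_h(\pm y\xi^n)\,dy+o(1).
\]
The probability measure $\omega_h(u)\,du/|u|$ concentrates on $|u|=1$, and $\xi^{-n}$ is not an endpoint of $E$. So this expression tends to $c(q)\xi^{-n/2}$ if $\xi^{-n}\in E$, and to $0$ otherwise. The theorem follows by dominated convergence.
\end{proof}

\end{document}
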